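\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\df}{def}
\newcommand*{\C}{\mathbb C}
\newcommand*{\R}{\mathbb R}
\newcommand*{\K}{\mathcal K}
\newcommand*{\E}{\mathcal E}
\newcommand*{\F}{\mathcal F}
\newcommand*{\N}{\mathcal N}
\newcommand*{\B}{\mathcal B}
\newcommand*{\HH}{\mathcal H}
\newcommand*{\DD}{\mathsf D}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\hot}{\mathbin{\hat\otimes}}

\begin{document}
\title[A $K$-theoretic Lance theorem and applications]{A $K$-theoretic Lance theorem for reduced group $C^*$-algebras and applications}
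\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a countable group is $K$-amenable if and only if its reduced $C^*$-algebra is $K$-nuclear in the sense of Skandalis, if and only if this algebra satisfies the universal coefficient theorem. The proof passes through a description of $K$-amenability which involves no $K$-theory: it is a stable, nonlinear form of Reiter's condition. As applications we show that $K$-amenability is an invariant of measure equivalence, that it passes from a lattice to the ambient group, and that the reduced $C^*$-algebra of a group with an infinite Kazhdan subgroup is never $KK$-equivalent to a nuclear $C^*$-algebra. It also follows that the universal coefficient theorem for $C_r^*(G)$ implies the Baum--Connes conjecture with coefficients for $G$.
\end{abstract}

\subjclass[2020]{19K35, 46L80, 22D25, 37A20}
\maketitle

\section{Introduction}

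Amenability of a discrete group $G$ can be read off from its group $C^*$-algebras in two ways. By Hulanicki's theorem it is equivalent to the injectivity of the regular representation $\lambda\colon C^*(G)\to C_r^*(G)$, and by Lance's theorem \cite{La} it is equivalent to the nuclearity of $C_r^*(G)$. Each of these conditions has a weaker version in Kasparov theory.

Following Cuntz \cite{Cu} and Julg and Valette \cite{JV}, a locally compact group $G$ is \emph{$K$-amenable} if the unit $1_G\in KK^G(\C,\C)$ is the class of a Fredholm module whose underlying representation is \emph{tempered}, that is, weakly contained in $\lambda$. All a-T-menable groups have this property \cite{HK,Tu}, and so do groups acting on trees with $K$-amenable stabilisers \cite{Pi}. For such groups, $K$-theory does not distinguish between full and reduced crossed products. The same holds for the exotic crossed products given by correspondence functors \cite{BEW} and, as Buss and Echterhoff showed in \cite{BE}, for the cross-sectional algebras of Fell bundles.

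The corresponding version of nuclearity is the \emph{$K$-nuclearity} of Skandalis \cite{Sk}. It holds for every $C^*$-algebra which is $KK$-equivalent to a nuclear one, hence for every $C^*$-algebra which satisfies the universal coefficient theorem (UCT). Skandalis showed that $C_r^*(G)$ is $K$-nuclear if $G$ is $K$-amenable. He also showed that it is not $K$-nuclear if $G$ is a lattice in $Sp(n,1)$, $n\geq2$, which gave the first counterexamples to the UCT. That argument combines property (T) with the Akemann--Ostrand property, and it does not apply to groups like $SL_3(\mathbb Z)$. As far as we know, the analogue of Lance's theorem has remained open. Our aim is to prove it: for every countable group $G$,
\[
G\text{ is $K$-amenable}\iff C_r^*(G)\text{ is $K$-nuclear}\iff C_r^*(G)\text{ satisfies the UCT}.
\]

The classical proof uses the trace to turn bimodules over $C_r^*(G)$ into unitary representations of $G$. In Kasparov theory this breaks down, because an operator which is Fredholm over $C_r^*(G)$ is rarely Fredholm over $\C$. The same difficulty arises if one induces a Fredholm module along a measurable cocycle. Induction shows that amenability, property (T) and the Haagerup property are invariants of measure equivalence (see \cite{Fu,DL}), but it does not directly give anything for $K$-amenability.

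We deal with both problems by leaving the linear category. Call a map between Hilbert spaces \emph{compact} if it is continuous and has relatively compact image. We show that $G$ is $K$-amenable if and only if there are almost equivariant compact maps
\[
\Psi\colon H'\to H'\oplus H''\quad\text{with}\quad \|v-\Psi(v)\|\geq1\quad\text{for all }v\in H',
\]
where $H'$ is an arbitrary orthogonal representation and $H''$ is a tempered one. For $H'=0$ this asks for almost invariant vectors in a tempered representation, which is a form of Reiter's condition for amenability. To construct such maps, we encode a homotopy of Kasparov modules in a triangular system of equations. These systems are not subject to any compactness condition, so they survive the use of a trace or a cocycle. Triangularity then allows us to restore compactness, one variable at a time.

Several of our tools come from earlier work. We return from $\Psi$ to a Fredholm module by means of the infinite-dimensional Bott--Dirac operator of Higson, Kasparov and Trout \cite{HKT,HK} and Witten's localisation argument \cite{Wi}. Compact perturbations of the identity are the setting of Leray--Schauder theory and of its equivariant refinement in \cite{BF}. Almost invariant projections are used as in the controlled $KK$-theory of Willett and Yu \cite{WY}.

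After the preliminaries in \S2 we prove the main result (Theorem~\ref{thm-main}) in \S3. In \S4 we apply it to measure equivalence, to lattices, and to the construction of $C^*$-algebras which are not $K$-nuclear. In the last section we add the UCT to the list of equivalent conditions, and we draw consequences for the Baum--Connes conjecture and for Fell bundles.

\section{Preliminaries}

\subsection{Conventions}
Groups are locally compact and second countable. Hilbert spaces, and $C^*$-algebras appearing in $KK$-groups, are separable. A real $G$-Hilbert space is called tempered if its complexification is. Tempered representations are stable under direct sums, subrepresentations and conjugation and, by Fell's absorption principle, under tensor products with arbitrary representations.

For a map $\Psi$ between $G$-spaces we write $g(\Psi)=g\circ\Psi\circ g^{-1}$. The letter $S$ always denotes a compact subset of $G$ containing the identity. An operator $x$ is \emph{$(S,\delta)$-invariant} if $\|g(x)-x\|\leq\delta$ for $g\in S$. A nonlinear map $\Psi$ is \emph{$(S,\delta)$-equivariant} if $\|g(\Psi)(v)-\Psi(v)\|\leq\delta$ for $g\in S$ and all $v$.

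Let $\E$ be a countably generated $G$-Hilbert module. The convex hull of an approximate unit of $\K(\E)$ contains an approximate unit which is asymptotically invariant, uniformly on compact sets, and which asymptotically commutes with a given adjointable operator (see \cite[Lemma 1.4]{Ka} and its proof). In particular, a real or complex $G$-Hilbert space carries $(S,\delta)$-invariant positive contractions of finite rank which are the identity on any prescribed finite-dimensional subspace.

Let $\N$ be a von Neumann algebra with a faithful normal semifinite trace. If $x,y\in\N$ are self-adjoint, $x-y\in L^2(\N)$, and $h$ is a Lipschitz function, then
\begin{equation}\label{eq-lip}
\|h(x)-h(y)\|_2\leq\Lip(h)\,\|x-y\|_2 .
\end{equation}
For a polynomial $h$ this well-known inequality follows by evaluating its difference quotient at the commuting operators of left multiplication by $x$ and right multiplication by $y$. The general case follows by approximation.

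Fix a Lipschitz function $h$ which is $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$. If $x$ is self-adjoint and $\|x^2-x\|$ is small, then $h(x)$ is a projection close to $x$. We say that it is obtained by \emph{rounding} $x$.

\subsection{$K$-nuclearity}\label{sec-knuc}
A Hilbert $B$-module with a left action of $B$ is \emph{nuclear} if all the completely positive maps $B\to M_n(B)$, $b\mapsto(\langle\xi_i,b\xi_j\rangle)_{i,j}$, are nuclear. The algebra $B$ is \emph{$K$-nuclear} if the unit of $KK(B,B)$ has a representative on a nuclear module. We need the following results of \cite{Sk}.
\begin{enumerate}
\item $K$-nuclearity is invariant under $KK$-equivalence. It holds for nuclear $C^*$-algebras, and for $C_r^*(G)$ if $G$ is countable and $K$-amenable.
\item If $B$ is $K$-nuclear, then $KK_*(B,\cdot)$ is half-exact on all extensions.
\item $B$ satisfies the UCT if and only if it is $KK$-equivalent to a commutative $C^*$-algebra. This property passes to retracts in $KK$.
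\end{enumerate}

\subsection{Almost invariant projections}
Let $\HH$ be a graded complex $G$-Hilbert space with grading operator $\eps$, and put $Q=\frac12(1-\eps)$. By a \emph{Fredholm projection} we mean a projection $P$ such that $P-Q$ is compact. It is \emph{supported} on a graded invariant subspace if $P-Q$ vanishes on the orthogonal complement. If $C_0(\R)$ is graded by parity, then
\begin{equation}\label{eq-cayley}
P=Q+i\eps\,\phi\big((x+i)^{-1}\big)
\end{equation}
defines a bijection between graded $*$-homomorphisms $\phi\colon C_0(\R)\to\K(\HH)$ and Fredholm projections. Indeed, both correspond to the unitaries $U=\eps(1-2P)\in1+\K(\HH)$ with $\eps U\eps=U^*$.

The comultiplication $\Delta(f)=f(x\hot1+1\hot x)$ of $C_0(\R)$ (see \cite{HKT}) therefore gives a product $P\#P'$ on $\HH\hot\HH'$, corresponding to $(\phi\hot\phi')\circ\Delta$. It is equivariant and respects supports. It is also uniformly continuous in $(P,P')$, with a modulus independent of $\HH$ and $\HH'$, since $\Delta((x+i)^{-1})$ is a limit of polynomials in the resolvents of the two variables. An even invariant unit vector $\Omega$, with rank one projection $p_\Omega$, gives the Fredholm projection $Q+p_\Omega$. This corresponds to $f\mapsto f(0)p_\Omega$ and acts as a unit for $\#$.

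\begin{lemma}\label{lem-control}
Suppose that for all $(S,\delta)$ there is a norm continuous path $(P_s)_{s\in[0,1]}$ of $(S,\delta)$-invariant Fredholm projections, on some graded $G$-Hilbert space, such that $P_0=Q+p_\Omega$ and $P_1$ is supported on a tempered subspace. Then $G$ is $K$-amenable.
\end{lemma}

\begin{proof}
Choose such paths $P^m_s$ on $\HH_m$ for $(S_m,1/m)$, where every compact set is eventually contained in $S_m$. Let $\HH$ be the infinite graded tensor product of the $\HH_m$ with respect to the vectors $\Omega_m$. As $t$ runs through $[m,m+1]$, let $(a,b)$ run along the segments from $(1,0)$ to $(1,1)$ and from $(1,1)$ to $(0,1)$, and put
\[
P_{t,r}=P^m_{ra}\,\#\,P^{m+1}_{rb},\qquad r\in[0,1].
\]
We regard this as a Fredholm projection on $\HH$ supported on $\HH_m\hot\HH_{m+1}$. The family is norm continuous, and it is asymptotically invariant as $t\to\infty$, uniformly in $r$ and on compact subsets of $G$. We have $P_{t,0}=Q+p_\Omega$. Since $\max(a,b)=1$, all $P_{t,1}$ are supported on one tempered subspace $\HH''$.

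Choose $t_j\to\infty$ with $\sup_r\|P_{t_{j+1},r}-P_{t_j,r}\|\to0$. On $\ell^2(\mathbb N)\otimes\HH$ consider the unilateral shift $V$, the projections $\mathbf Q=1\otimes Q$ and $\mathbf P_r=\bigoplus_jP_{t_j,r}$, and
\[
X_r=(V\mathbf P_r+1-\mathbf P_r)^*\,(V\mathbf Q+1-\mathbf Q).
\]
Modulo $C([0,1],\K)$, the family $\mathbf P$ is invariant and commutes with $V$, and both brackets are isometries with range projection $1-(1-VV^*)\mathbf Q$. Moreover, $g\mapsto g(\mathbf P)-\mathbf P$ is norm continuous. So $X$ is a homotopy of $G$-Fredholm modules.

The operator $X_0=V^*\otimes p_\Omega+1\otimes(1-p_\Omega)$ is an invariant co-isometry whose kernel is the trivial representation, so it represents $1_G$. The operator $X_1$ is the direct sum of an identity and an operator on the tempered space $\ell^2(\mathbb N)\otimes\HH''$.
\end{proof}

\section{The main result}

Our proof passes through two auxiliary notions. The first records what remains of a homotopy of Kasparov modules after applying a trace.

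\begin{definition}
A \emph{tracial $(S,\delta)$-chain} consists of
\begin{enumerate}
\item[(i)] a von Neumann algebra $\N$ with separable predual, a faithful normal semifinite trace $\Tr$, and a continuous trace-preserving action of $G$;
\item[(ii)] pairwise orthogonal invariant projections $e,q,z\in\N$ such that $\Tr(e)=1$ and $zL^2(\N)$ is tempered;
\item[(iii)] $(S,\delta)$-invariant projections $P_0,\dots,P_k\in\N$ such that
\[
P_i-P_0\in L^2(\N),\qquad\|P_i-P_{i-1}\|\leq\tfrac14,\qquad P_0\geq q+e,\qquad q\leq P_k\leq q+z.
\]
\end{enumerate}
\end{definition}

\begin{definition}\label{def-tri}
Let $H_1,\dots,H_{k+1}$ be real $G$-Hilbert spaces, with $H_{k+1}$ tempered. Put $H'=H_1\oplus\dots\oplus H_k$ and $H=H'\oplus H_{k+1}$. A \emph{triangular system} on these spaces consists of
\begin{enumerate}
\item[(i)] a Lipschitz map $T\colon H'\to H$ whose component $T_i(v)\in H_i$ depends only on $v_1,\dots,v_{i-1}$;
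\item[(ii)] a bounded, weakly continuous family $(A_v)_{v\in H'}$ of positive operators on $H$ with $A_{gv}=g(A_v)$.
\end{enumerate}
Writing $|w|_v=\langle A_vw,w\rangle^{1/2}$, we require that
\begin{equation}\label{eq-tri}
|v-T(v)|_v\geq1\quad\text{for all }v\in H'.
\end{equation}
The system is \emph{bounded} if $T$ has bounded image. Its \emph{defect} at $g\in G$ is
\[
\df(g)=\sup_{v\in H'}|g(T)(v)-T(v)|_v .
\]
\end{definition}

\begin{theorem}\label{thm-main}
For a second countable locally compact group $G$ the following are equivalent.
\begin{enumerate}
\item $G$ is $K$-amenable.
\item For all $(S,\delta)$ there is a tracial $(S,\delta)$-chain.
\item For all $(S,\delta)$ there is a triangular system with defect at most $\delta$ on $S$.
\item For all $(S,\delta)$ there are real $G$-Hilbert spaces $H'$ and $H''$, with $H''$ tempered, and an $(S,\delta)$-equivariant compact map $\Psi\colon H'\to H'\oplus H''$ such that $\|v-\Psi(v)\|\geq1$ for all $v\in H'$.
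\end{enumerate}
If $G$ is discrete, they are also equivalent to the following.
\begin{enumerate}
\item[(5)] $C_r^*(G)$ is $K$-nuclear.
\item[(6)] There is a unital $*$-homomorphism from $C_r^*(G)$ to a separable unital $K$-nuclear $C^*$-algebra which has a tracial state.
\end{enumerate}
\end{theorem}

We prove the implications in a series of lemmas, in the order in which the conditions are listed.

\begin{lemma}\label{lem-chain}
Each of the conditions \textup{(1)} and \textup{(6)} implies \textup{(2)}.
\end{lemma}

\begin{proof}
In both cases we have a unital $C^*$-algebra $B$ with trivial action and a tracial state $\tau$, and a cycle $(\E,F)$ for $KK^G(\C,C([0,1],B))$, with $F=F^*$, whose fibre $\E_0$ is $B$ in even degree. In case (1) take $B=\C$ and a homotopy with $\E_1$ tempered. In case (6) let $B$ be the given algebra, and let $w_g\in B$ be the image of $\lambda_g$. Take a homotopy from the identity bimodule to a nuclear one, compress it by the image of $1\in B$, and let $G$ act by left multiplication with the $w_g$.

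As before, let $\eps$ be the grading operator and $Q=\frac12(1-\eps)$. Let $u$ run through an even, asymptotically invariant approximate unit of $\K(\E)$ which asymptotically commutes with $F$, and put
\[
P=\tfrac12\Big(1-\cos(\pi u)\,\eps-\sin(\pi u)^{1/2}\,F\,\sin(\pi u)^{1/2}\Big).
\]
Then $P-Q$ is compact. Since $\sin(\pi u)\to0$ strictly and $F$ anticommutes with $\eps$, we have $P^2-P\to0$, and $g(P)-P\to0$ uniformly on $S$. The fibre of $P$ at $0$ tends to $1$ in norm. Fix $u$ so that all these errors are very small. Then fix $u'$ in the same approximate unit, almost invariant on $S$, such that $u'(P-Q)$ is very close to $P-Q$.

Next we move $P$ to a constant field. For $t\in[0,1]$ choose an even compact operator $W^t\colon\E\to C([0,1],\E_t)$ whose fibre at $t$ is $u'_t$. The fibrewise norm of a compact operator is continuous. Hence, over a neighbourhood of $t$, the operator $W^t$ is almost invariant on $S$ and $(W^t)^*W^t$ is close to $u'^2$. Choose $0=t_0<\dots<t_n=1$ and a partition of unity $\sum\chi_j^2=1$ subordinate to the neighbourhoods of the $t_j$, with $\chi_0(0)=\chi_n(1)=1$. Put
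\[
\E'=\bigoplus_j\E_{t_j},\qquad W=(\chi_jW^{t_j})_j\colon\E\to C([0,1],\E').
\]
Then $W$ is even and almost invariant on $S$, and $W^*W$ is close to $u'^2$. If $Q'$ is the odd projection of $\E'$, it follows that $Q'+W(P-Q)W^*$ is almost idempotent and almost invariant.

Let $e$ and $z$ be the projections of $\E'$ onto $\E_0$ and $\E_1$. Rounding gives a path of $(S,\delta/2)$-invariant projections in $Q'+\K(\E')$ which starts at $Q'+e$ and ends in $Q'+z\K(\E')z$. Take a fine subdivision of this path, approximate the compact parts by self-adjoint operators of finite rank, and round again. This leaves the initial point unchanged, and it can be done so that the end point keeps its form. Call the resulting projections $P_0,\dots,P_k$.

Let $\N$ be the commutant of the right action of $B$ on $\E'\otimes_BL^2(B,\tau)$, with its canonical trace. It receives a homomorphism from the adjointable operators on $\E'$, which maps finite rank operators into $L^2(\N)$, and $\Tr(e)=1$. The action of $G$ on $\E'$ gives unitaries $U_g\in\N$, and we let $G$ act on $\N$ by conjugation. Put $q=Q'(1-z)$. By \eqref{eq-lip} we have $P_i-Q'\in L^2(\N)$.

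It remains to see that $zL^2(\N)$ is tempered. In case (1) this space is $\E_1\otimes\overline{\E'}$. In case (6) the map $B\to\K(\E_1)$, $b\mapsto y^*by$, is nuclear for every finite rank operator $y$ on $\E_1$. So $B\to z\N z$ is weakly nuclear. By \cite[Theorem 3.8.5]{BO}, the left action of $B$ and the right action of $\N$ on $zL^2(\N)$ then define a representation of $B\otimes_{\min}\N^{\mathrm{op}}$. The group acts through the unitaries $w_g\otimes(U_g^*)^{\mathrm{op}}$, and these form a tempered representation because $w$ does.
\end{proof}

The following lemma lets us ignore boundedness when we construct triangular systems.

\begin{lemma}\label{lem-trunc}
For every triangular system and every $\delta>0$ there is a bounded one whose defect exceeds the original defect by at most $2\delta$ at each $g\in G$.
\end{lemma}

\begin{proof}
Let $\varrho\colon H'\to H'$ retract each $H_i$ radially onto the ball of radius $M_i$. This map is equivariant and Lipschitz. We choose the radii successively: the number $L_i=1+\sup_v\|T_i(\varrho v)\|$ depends only on $M_1,\dots,M_{i-1}$, and we put $\eta_i=\delta/(kL_i)$ and $M_i=L_i+1/\eta_i$. Replace $T$ by $T\circ\varrho$, and replace $|w|_v^2$ by
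\[
|w|_{\varrho v}^2+\sum_{i\leq k}\eta_i^2\|w_i\|^2 .
\]
If $\varrho v=v$, then \eqref{eq-tri} is inherited. Otherwise $\|v_i\|>M_i$ for some $i$, and then $\eta_i\|v_i-T_i(\varrho v)\|\geq1$. The claim about the defect follows from $g(T\circ\varrho)=g(T)\circ\varrho$ and $\sum_i2L_i\eta_i\leq2\delta$.
\end{proof}

The next lemma is the heart of the proof. We consider the equations $\phi_i=2P_i\phi_{i-1}$ along a chain. An approximate solution would make all vectors grow, whereas an index argument forces $\phi_k$ to have a kernel.

\begin{lemma}\label{lem-system}
If there is a tracial $(S,\delta)$-chain with $\delta\leq1$, then there is a bounded triangular system whose defect is at most $14\delta$ on $S$ and at most $14$ on all of $G$.
\end{lemma}

\begin{proof}
Write $L^2=L^2(\N)$ and $p=q+e$. We use the following spaces, regarded as real Hilbert spaces:
\[
H_1=\dots=H_{k-1}=L^2p,\qquad H_k=qL^2p,\qquad H_{k+1}=zL^2p .
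\]
To $v\in H'$ we associate the elements
\[
\phi_0=p,\qquad\phi_i=2^ip+v_i\quad(0<i<k),\qquad\phi_k=2^kq+v_k
\]
of $\N+L^2$. Define
\[
T_i(v)=2P_i\phi_{i-1}-2^ip\quad(0<i<k),\qquad T_k(v)+T_{k+1}(v)=2P_k\phi_{k-1}-2^kq .
\]
These elements lie in the required spaces because $(P_i-1)p=(P_i-P_0)p\in L^2$, $P_kp=q$ and $P_k\leq q+z$. The map $T$ is continuous and affine, and it is triangular.

Suppose for a moment that $v_k\in\N$, and put $a(v)=(p-|\phi_k|)_+$. Then $a(0)=e$. Apply \eqref{eq-lip} in $M_2(\N)$ to $h(t)=(1-|t|)_+$ and the matrices $\left(\begin{smallmatrix}0&\phi_k^*\\ \phi_k&0\end{smallmatrix}\right)$. This gives $\|a(v)-a(v')\|_2\leq\sqrt2\,\|v_k-v_k'\|_2$. So $a$ extends to a continuous equivariant map $H'\to L^2$. We claim that $a=a(v)$ always satisfies
\begin{equation}\label{eq-a}
0\leq a\leq p,\qquad\|\phi_ka\|_2\leq\|a\|_2,\qquad\|a\|_2\geq1 .
\end{equation}
By continuity we may assume that $v_k\in f\N(f+e)$ for a projection $f\leq q$ of finite trace. The first two relations then follow from functional calculus. For the third, note that the left support of $\phi_k(f+e)$ lies under $f$. So its right support has trace at most $\Tr(f)$, and $\phi_k$ annihilates a subprojection of $f+e$ of trace at least $\Tr(e)=1$. On this subprojection $a$ is the identity.

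Put $y_i=\phi_ia\in L^2$ and $N(v)=\big(\sum_{i=0}^{k-1}\|y_i\|_2^2\big)^{1/2}$. The function $N$ is continuous and invariant, and $N\geq\|y_0\|_2=\|a\|_2\geq1$. For $w\in H$ define
\[
|w|_v=\frac6{N(v)}\,\|w\,a(v)\| ,
\]
where $a(v)$ multiplies every component on the right. These seminorms come from a family $(A_v)$ as in Definition~\ref{def-tri}.

To check \eqref{eq-tri}, put $r_0=0$ and $r_i=y_i-2P_iy_{i-1}$ for $1\leq i\leq k$. Then
\[
r:=\Big(\sum_i\|r_i\|_2^2\Big)^{1/2}=\|(v-T(v))a\| .
\]
We have $(1-P_i)y_i=(1-P_i)r_i$. Hence, for $0\leq i<k$,
\begin{align*}
\|y_i\|_2&\leq\|P_{i+1}y_i\|_2+\|(1-P_i)y_i\|_2+\|(P_i-P_{i+1})y_i\|_2\\
&\leq\tfrac12\|y_{i+1}\|_2+\tfrac12\|r_{i+1}\|_2+\|r_i\|_2+\tfrac14\|y_i\|_2 .
\end{align*}
Now take $\ell^2$-norms over $i$, and use that $\|y_k\|_2\leq\|y_0\|_2$ by \eqref{eq-a}. We get $\frac34N\leq\frac12N+\frac32r$, that is, $6r\geq N$. This is \eqref{eq-tri}.

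Finally, the components of $(g(T)(v)-T(v))a$ are $2(g(P_i)-P_i)y_{i-1}$, with the last two components combined as above. So $\df(g)\leq12\max_i\|g(P_i)-P_i\|$. This is at most $12\delta$ on $S$ and at most $12$ everywhere, and Lemma~\ref{lem-trunc} finishes the proof.
\end{proof}

\begin{lemma}\label{lem-galerkin}
Condition \textup{(3)} implies \textup{(4)}.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-trunc} we may start from a bounded system with defect at most $\delta\leq\frac1{10}$ on $S$. Let $L\geq1$ be a bound for $\Lip(T)$, for all $\|T(v)\|$ and for all $\|A_v\|^{1/2}$. Put
\[
\eta=\delta/L^2,\qquad M=\eta^{-1}\big(1+L(\eta^{-1}+L)\big),
\]
and let $\mathbb B$ be the closed ball of radius $M+1$ in $H'$. With these constants fixed, let $\sigma>0$ be small. We write $o(1)$ for terms which tend to zero with $\sigma$, uniformly in $v\in\mathbb B$ and $g\in S$.

There is an $(S,\sigma)$-invariant positive contraction $u=u_1\oplus\dots\oplus u_{k+1}$ of finite rank on $H$ such that
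\begin{equation}\label{eq-u}
\|(1-u)\,g\,T(uv)\|\leq\sigma\quad\text{for all }v\in\mathbb B,\ g\in S.
\end{equation}
Indeed, the $u_i$ can be chosen one after the other, because $S\cdot T_i(u\mathbb B)$ is a relatively compact set which depends only on $u_1,\dots,u_{i-1}$. This is where triangularity is used.

Fix a Lipschitz function $\chi_0\colon[0,\infty)\to[0,1]$ which is $1$ on $[0,2]$ and $0$ on $[3,\infty)$. For $v\in\mathbb B$ put $\chi(v)=\chi_0(\|v-uv\|/\eta)$ and
\[
R_v=\big(\eta^2u^2+\eta^{-2}(1-u^2)+\chi(v)\,uA_vu\big)^{1/2},\qquad\Phi(v)=R_v\big(v-T(uv)\big).
\]
Then $\eta\leq R_v\leq\eta^{-1}+L$, the operator $R_v-\eta^{-1}$ is supported on the range of $u$, and $R_v$ is norm continuous in $v$.

We first show that $\|\Phi(v)\|\geq\frac12$. Put $d=v-T(uv)$. We may assume that $\|\Phi(v)\|\leq1$. Since $(1-u)^2\leq1-u^2$, this gives $\|(1-u)d\|\leq\eta$. By \eqref{eq-u} we get $\|v-uv\|\leq2\eta$, so that $\chi(v)=1$ and
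\[
\|ud-(v-T(v))\|\leq\eta+2L\eta\leq3L\eta .
\]
Hence $\|\Phi(v)\|\geq|ud|_v\geq1-3L^2\eta=1-3\delta\geq\frac12$ by \eqref{eq-tri}.

Next we estimate $g(\Phi)-\Phi$ for $g\in S$. The map $g(\Phi)$ is given by the same formulas as $\Phi$, with $g(u)$ and $g(T)$ in place of $u$ and $T$. This substitution changes $R_v$ by $o(1)$ in norm. Therefore
\[
g(\Phi)(v)-\Phi(v)=-R_vw+o(1),\qquad\text{where }w=g(T)(g(u)v)-T(uv).
\]
We have $\|w\|\leq2L$, and $\|(1-u)w\|\leq2\sigma$ by \eqref{eq-u}. If $\chi(v)\neq0$, then $\|v-uv\|\leq3\eta$. In that case $w$ is within $6L\eta+o(1)$ of $g(T)(v)-T(v)$, and so $|uw|_v\leq7\delta+o(1)$. In all cases,
\[
\|R_vw\|\leq\eta\|w\|+\eta^{-1}\langle(1-u^2)w,w\rangle^{1/2}+\chi(v)^{1/2}|uw|_v\leq9\delta+o(1).
\]
So $\Phi$ is $(S,10\delta)$-equivariant on $\mathbb B$ if $\sigma$ is small enough.

Let $\theta(v)\in[0,1]$ be a continuous function of $\|v\|$ which is $1$ for $\|v\|\leq M$ and $0$ for $\|v\|\geq M+1$. Define $\Phi'(v)=\theta(v)\Phi(v)+(1-\theta(v))\eta^{-1}v$ on $H'$. This map is again $(S,10\delta)$-equivariant. For $M\leq\|v\|\leq M+1$ we have
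\[
\langle\Phi(v),v\rangle\geq\eta\|v\|^2-L(\eta^{-1}+L)\|v\|\geq\|v\|,
\]
so $\|\Phi'(v)\|\geq\frac12$ everywhere. Moreover,
\[
\eta^{-1}v-\Phi'(v)=\theta(v)\Big((\eta^{-1}-R_v)\big(v-T(uv)\big)+\eta^{-1}T(uv)\Big)
\]
defines a compact map. Thus $\Psi(v)=v-2\Phi'(\eta v/2)$ satisfies (4) for $(S,20\delta)$.
\end{proof}

\begin{lemma}\label{lem-quant}
Condition \textup{(4)} implies \textup{(1)}.
\end{lemma}

\begin{proof}
We verify the hypothesis of Lemma~\ref{lem-control}. Let $\delta>0$ be small. By rescaling, (4) gives an $(S,\delta)$-equivariant compact map $\Psi$ with $\|v-\Psi(v)\|\geq2/\delta$ on $H'$. Extend it to $H=H'\oplus H''$ by composing with the projection onto $H'$. Put $L=\sup\|\Psi\|\geq2/\delta$ and $\sigma=\delta/L$.

\emph{Step 1: a finite-dimensional approximation.}
Choose a finite-dimensional subspace $V_0$ such that the image of $\Psi$ lies within distance $\delta$ of it. Choose $(S,2^{-n}\sigma)$-invariant positive contractions $u_n$, $n\geq1$, of finite rank which preserve $H'$, are the identity on $V_0$, satisfy $u_{n+1}u_n=u_n$, and tend strongly to $1$. Then
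\[
\alpha=1+\sum_{n\geq1}(1-u_n)
\]
is a self-adjoint operator with compact resolvent. It is the identity on $V_0$, and $\|g(\alpha)-\alpha\|\leq\sigma$ for $g\in S$.

The set $C=\{v:\|\alpha v\|\leq L/\sigma\}$ is compact. So there are a finite-dimensional spectral subspace $V=V'\oplus V''\supseteq V_0$ of $\alpha$ and a map $\Psi_1\in C_c^\infty(V,V_0)$, bounded by $L$, such that $\|\Psi_1-\Psi\|\leq2\delta$ on $S^{-1}C$. Here we extend $\Psi_1$ to $H$ by composing with the projection $p_V$ onto $V$.

For $x\in V$ put $\Phi(x)=\alpha x-\Psi_1(x)=\alpha(x-\Psi_1(x))$. On $V'\cap C$ we have $\|\Phi\|\geq2/\delta-2\delta$, and on $V'\setminus C$ we have $\|\Phi\|\geq L/\sigma-L\geq2/\delta$. As $\Phi$ is Lipschitz, there is $\eta>0$ such that
\begin{equation}\label{eq-tube}
\|\Phi\|\geq1/\delta\quad\text{on}\quad Z=\{(x',x'')\in V'\oplus V'':\|x''\|\leq\eta\}.
\end{equation}

Let $g\in S$ and $E_g=g(\Psi_1)-\Psi_1$. We have $\|E_g\|\leq5\delta$ on $C$ and $\|E_g\|\leq2L$ everywhere. So $\|E_g(x)\|\leq5\delta+2\sigma\|\alpha x\|$ on the domain of $\alpha$. Choose a finite rank spectral projection $p\geq p_V$ of $\alpha$ so large that the operators $b_g=\Lip(\Psi_1)\,p_V\,g^{-1}(1-p)$ have norm at most $\sigma$ for $g\in S$. Comparing $E_g(x)$ with $E_g(px)$, we obtain
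\begin{equation}\label{eq-Eg}
\|E_g(x)\|\leq5\delta+2\sigma\|\alpha px\|+\|b_gx\|\quad\text{for all }x\in H,\ g\in S.
\end{equation}

\emph{Step 2: the Bott--Dirac operator.}
Let $\F(H)$ be the tensor product of the symmetric and the antisymmetric Fock space over the complexification of $H$. We grade it by the parity of the second factor and denote the vacuum by $\Omega$. Let $a_j^*$ and $f_j^*$ be the bosonic and fermionic creation operators for an orthonormal basis $(e_j)$ of $H$. For $\hbar>0$ and a self-adjoint operator $b$ on $H$ put
\[
\DD(b)=\sqrt{2\hbar}\,\sum_{j,l}\langle be_j,e_l\rangle\,(a_jf_l^*+a_j^*f_l).
\]
This odd self-adjoint operator is independent of the basis and linear in $b$. It satisfies $g(\DD(b))=\DD(g(b))$ and $\DD(b)^2=2\hbar\,d\Gamma(b^2)$, where $d\Gamma$ denotes second quantisation on both factors. It follows that $D_0=\DD(\alpha)$ has compact resolvent and kernel $\C\Omega$. It also follows that, for $g\in S$,
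\begin{equation}\label{eq-D0}
\|(g(D_0)-D_0)\xi\|\leq\sigma\|\DD(1)\xi\|\leq\sigma\|D_0\xi\| .
\end{equation}
Here $\xi$ is at first a finite particle vector built from the domain of $\alpha$. Such vectors form a core for both $D_0$ and $g(D_0)$. Hence the two operators have the same domain, and \eqref{eq-D0} holds on it.

For a finite-dimensional subspace $W\subseteq H$, the substitution $a_j=(x_j+\hbar\partial_j)/\sqrt{2\hbar}$ identifies $\F(H)$ with $L^2(W,\Lambda W_\C)\hot\F(W^\perp)$. Let $c(e_j)=f_j^*+f_j$ be Clifford multiplication. If a bounded continuous map $E\colon H\to W$ factors through $p_W$, then pointwise Clifford multiplication defines an operator $c(E)$ on $\F(H)$. It does not depend on $W$, and $g(c(E))=c(g(E))$. Put
\[
D_s=D_0-s\,c(\Psi_1),\qquad s\in[0,1].
\]
These operators have compact resolvents, and $\|D_0\xi\|\leq2L\|(D_s+i)\xi\|$.

Let $b$ have finite rank, with $b^*b\leq\kappa^2\alpha^2$. Diagonalising $b^*b$ and using $x_j^2\leq\hbar(2a_j^*a_j+1)$, we see that multiplication by the function $\|bx\|$ satisfies
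\[
\big\|\,\|bx\|\,\xi\,\big\|^2\leq\kappa^2\|D_0\xi\|^2+\hbar\Tr(b^*b)\|\xi\|^2 .
\]
We apply this to $2\sigma\alpha p$ and to $b_g$, whose Hilbert--Schmidt norms are bounded independently of $g$ and $\hbar$. Together with \eqref{eq-Eg} and \eqref{eq-D0}, it shows that for small $\hbar$
\[
\|(g(D_s)-D_s)\xi\|\leq6\delta\|\xi\|+4\sigma\|D_0\xi\|\leq14\delta\|(D_s+i)\xi\| .
\]
So all the resolvents $(D_s+i)^{-1}$ are $(S,14\delta)$-invariant. By \eqref{eq-D0} the same is true of $(tD_0+i)^{-1}$ for $t\geq1$, and these converge in norm to $-ip_\Omega$ as $t\to\infty$. Through \eqref{eq-cayley} we obtain a path of $(S,14\delta)$-invariant Fredholm projections from $Q+p_\Omega$ to $P=Q+i\eps(D_1+i)^{-1}$.

\emph{Step 3: localisation.}
Use an eigenbasis of $\alpha$, with eigenvalues $\alpha_j$. Then $D_1=D_V\hot1+1\hot\DD(\alpha|_{V^\perp})$, where $D_V=\hbar\sum_j\alpha_j(f_j^*-f_j)\partial_j+c(\Phi)$. We have
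\[
D_V^2=-\hbar^2\sum_j\alpha_j^2\partial_j^2+\|\Phi\|^2+\hbar\sum_j\alpha_j(f_j^*-f_j)\,c(\partial_j\Phi).
\]
The derivatives of $\Phi$ are bounded, so $D_1^2+1\geq\|\Phi\|^2$ for small $\hbar$. By \eqref{eq-tube}, the characteristic function of $Z$ satisfies $\|1_Z(D_1+i)^{-1}\|\leq\delta$.

Let $e'$ be the projection onto $\F(H')\subseteq\F(H)$. In the variable $x''$, every vector in its range is a Gaussian of variance $\hbar/2$. So $\|(1-1_Z)e'\|\leq\delta$ for small $\hbar$, and then $\|e'(P-Q)\|\leq2\delta$. Thus $P$ is within $4\delta$ of $Q+(1-e')(P-Q)(1-e')$. Rounding the segment between these two operators, we continue our path to a Fredholm projection supported on
\[
(1-e')\F(H)=\F(H')\hot\big(\F(H'')\ominus\C\Omega\big).
\]
This space is tempered, and the whole path is $(S,O(\delta))$-invariant with a universal constant. So Lemma~\ref{lem-control} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
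Lemmas \ref{lem-chain}, \ref{lem-system}, \ref{lem-galerkin} and \ref{lem-quant} give (1)$\Rightarrow$(2)$\Rightarrow$(3)$\Rightarrow$(4)$\Rightarrow$(1). Let $G$ be discrete. Then (1)$\Rightarrow$(5) is Skandalis' result from \S\ref{sec-knuc}, and (5)$\Rightarrow$(6) holds because $C_r^*(G)$ has a tracial state. The implication (6)$\Rightarrow$(2) is contained in Lemma~\ref{lem-chain}.
\end{proof}

\begin{remark}
As in Lance's theorem, discreteness is needed for (5): the group $SL_3(\R)$ has a nuclear $C^*$-algebra, but it has property (T) and is not $K$-amenable. The trace is needed in (6), since $C_r^*(G)$ embeds unitally into a nuclear $C^*$-algebra whenever $G$ is exact.
\end{remark}

\section{Some applications}

\subsection{Measure equivalence and lattices}
Let $G$ act on a standard probability space $(X,\mu)$, preserving the measure, and let $c\colon G\times X\to\Lambda$ be a Borel cocycle with values in another locally compact group. Every $\Lambda$-Hilbert space $H$ induces a $G$-Hilbert space $L^2(X,H)$, with $(gv)(gx)=c(g,x)v(x)$.

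\begin{theorem}\label{thm-cocycle}
Suppose that the $G$-Hilbert space $L^2(X,L^2(\Lambda))$ is tempered. If $\Lambda$ is $K$-amenable, then so is $G$.
\end{theorem}

\begin{proof}
Let $S\subseteq G$ and $0<\delta\leq1$ be given. There is a compact set $S'\subseteq\Lambda$ such that
\begin{equation}\label{eq-tight}
\mu\{x:c(g,x)\notin S'\}\leq\delta^2\quad\text{for all }g\in S.
\end{equation}
To see this, take a compactly supported unit vector $\xi\in L^2(\Lambda)$. The set $S\cdot(1\otimes\xi)$ is norm compact, so its elements are uniformly small outside the product of $X$ with some compact subset of $\Lambda$.

Induction preserves weak containment, as one checks on simple functions by means of \eqref{eq-tight}. So every tempered representation of $\Lambda$ induces a tempered representation of $G$.

By Lemmas~\ref{lem-chain} and~\ref{lem-system}, $\Lambda$ has a bounded triangular system $(T,A)$ whose defect is at most $14\delta$ on $S'$ and at most $14$ everywhere. On the spaces $L^2(X,H_i)$ define
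\[
\tilde T(v)(x)=T(v(x)),\qquad(\tilde A_vw)(x)=A_{v(x)}w(x).
\]
The family $\tilde A$ is equivariant and bounded, and it is weakly continuous by dominated convergence. Integrating the square of \eqref{eq-tri} shows that $(\tilde T,\tilde A)$ is a triangular system for $G$. Since $g(\tilde T)(v)(gx)=c(g,x)(T)\big(v(gx)\big)$, the square of its defect at $g\in S$ is at most
\[
\int_X\df\big(c(g,x)\big)^2\,d\mu(x)\leq2\cdot14^2\delta^2 .
\]
So $G$ satisfies condition (3) of Theorem~\ref{thm-main}.
\end{proof}

Recall that countable groups $G$ and $\Lambda$ are \emph{measure equivalent} if they have commuting, free, measure-preserving actions on a standard measure space $\Sigma$, each with a fundamental domain of finite nonzero measure.

\begin{corollary}\label{cor-ME}
\leavevmode
\begin{enumerate}
\item A countable group which is measure equivalent to a $K$-amenable group is $K$-amenable.
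\item Let $\Lambda$ be a closed subgroup of $G$ such that $G/\Lambda$ has an invariant probability measure, for instance a lattice. Then $G$ is $K$-amenable if and only if $\Lambda$ is.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm-cocycle} to the usual cocycles on $X=\Sigma/\Lambda$ and on $X=G/\Lambda$. The space $L^2(X,L^2(\Lambda))$ is then $L^2(\Sigma)$ or $L^2(G)$, and in both cases it is a multiple of the regular representation of $G$. The other implication in (2) holds because tempered representations remain tempered on closed subgroups.
\end{proof}

\subsection{$C^*$-algebras which are not $K$-nuclear}
$K$-amenability passes to subgroups, and it fails for infinite discrete groups with property (T) \cite{Cu,JV}. So Theorem~\ref{thm-main} extends Skandalis' examples as follows.

\begin{corollary}
Let $G$ be a countable group which is not $K$-amenable, for instance a group with an infinite Kazhdan subgroup, such as $SL_n(\mathbb Z)$ for $n\geq3$. Let $G$ act on a separable unital $C^*$-algebra $A$ with an invariant tracial state. Then $A\rtimes_rG$ is not $KK$-equivalent to any nuclear $C^*$-algebra, and it fails the UCT. In particular, this holds for $C_r^*(G)$.
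\end{corollary}

\begin{proof}
The crossed product has a tracial state and contains $C_r^*(G)$ unitally. By the implication (6)$\Rightarrow$(1) it is not $K$-nuclear.
\end{proof}

The same implication shows that a countable group $G$ is $K$-amenable as soon as $C_r^*(G)$ embeds unitally into $C_r^*(\Lambda)$ for some countable $K$-amenable group $\Lambda$.

\section{The universal coefficient theorem}

Tu \cite{Tu} proved the UCT for the $C^*$-algebras of a-T-menable groups. To complete the equivalence stated in the introduction, we need it for all countable $K$-amenable groups.

\begin{theorem}\label{thm-UCT}
For a countable group $G$ the following are equivalent.
\begin{enumerate}
\item $G$ is $K$-amenable.
\item $C_r^*(G)$ satisfies the UCT.
\item $C_r^*(G)$ is $KK$-equivalent to a nuclear $C^*$-algebra.
\end{enumerate}
If they hold, then $G$ satisfies the Baum--Connes conjecture with coefficients.
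\end{theorem}

Nishikawa \cite{Ni} derived the Baum--Connes conjecture from a representative of $1_G$ which is suitably local over the universal proper $G$-space. We have no such space at hand, and we produce one from tensor powers. They are scaled as in the fermionic central limit theorem \cite{Hu}, and the resulting algebra is analogous to that of \cite{HK}.

\begin{lemma}\label{lem-proper}
Let $G$ be countable and $K$-amenable. Then there is an extension $0\to J\to E\to B\to0$ of separable $G$-algebras such that $J$ is $KK^G$-contractible, $B$ is proper, and $1_G$ factors through $E$ in $KK^G$.
\end{lemma}

\begin{proof}
By Voiculescu's theorem, every class in $KK(C_r^*(G),\C)$ has a representative on a multiple of $\lambda$ (see \cite[\S8.4]{HR}). So there is a cycle $(\E,F)$ for $KK^G(\C,C[0,1])$ such that $\E_0=\C$ and $H=\E_1$ is a multiple of $\lambda$.

We first make it unbounded, following \cite{BJ}. We may take $F$ to be a self-adjoint contraction. After replacing it by $(1-h)F(1-h)$, with an even strictly positive contraction $h\in\K(\E)$, we may assume that $1-F^2$ is strictly positive. Choose $f_n\in C_c((0,1])$ with values in $[0,1]$, equal to $1$ on $[1/n,1]$, such that the operators $F_n=F(1-f_n(1-F^2))$ satisfy $\sum_n\|g(F_n)-F_n\|<\infty$ for all $g$. Then $D=F+\sum_nF_n$ is obtained from $F$ by an odd proper function $(-1,1)\to\R$. So $D$ is odd, self-adjoint and regular, with compact resolvent, and $g(D)-D\in\K(\E)$.

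For $t=n+s$ with $n\in\mathbb N$ and $s\in[0,1]$, put $H_t=H^{\hat\otimes n}\hot\E_s$. These spaces form a $G$-Hilbert $C_0[0,\infty)$-module $\mathcal X$, which is full because each $F_s$ has index one. So $J=\K(\mathcal X)$ is $KK^G$-contractible.

Let $a$ be a homogeneous operator on $\E$ with $a_0=0$. Let $\Sigma(a)_t$ be the sum of $n$ copies of $a_1$, acting on the first $n$ tensor factors, and of $a_s$, acting on the last. The map $\Sigma$ preserves graded commutators. Put
\[
m(a)=(1+t)^{-1}\Sigma(a)\quad(a\text{ even}),\qquad\psi(b)=(1+t)^{-1/2}\Sigma(b)\quad(b\text{ odd}).
\]
Then $\|m(a)\|\leq\|a\|$ and $\psi(b)^2=m(b^2)$, so $\psi$ is bounded as well, and
\begin{equation}\label{eq-comm}
[m(a),m(a')]=\frac{m([a,a'])}{1+t},\qquad[m(a),\psi(b)]=\frac{\psi([a,b])}{1+t}.
\end{equation}
By \cite{BJ}, the operator $\mathbf D=\psi(D)$ is self-adjoint and regular, and its resolvent is compact over bounded intervals. We have $g(\mathbf D)=\mathbf D+\psi(g(D)-D)$.

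Let $M$ be the unital $C^*$-algebra generated by the grading operator and by all $m(a)$ and $\psi(b)$ with $a$ and $b$ compact. Let $E$ be generated by $J$ and by the sets $Mf(\mathbf D)M$, $f\in C_0(\R)$. The Neumann series for $(g(\mathbf D)+i\kappa)^{-1}$, with $\kappa$ large, shows that $E$ is $G$-invariant. Put $B=E/J$.

By \eqref{eq-comm}, each $m(a)$ gives a central multiplier of $B$. It depends only on $a_1$ and has norm at most $\|a_1\|$. So we obtain an equivariant linear contraction $\nu$ from the even part of $\K(H)$ to the central multipliers of $B$.

Now apply \eqref{eq-comm} to $\mathbf D^2=m(D^2)$ and to the dense set of compact operators which have bounded commutator with $D^2$. It shows that $R=(1+\mathbf D^2)^{-1}$ commutes with $M$ modulo $J$. So the image $r$ of $R$ in $B$ is central and strictly positive. In particular, the centre $C_0(Y)$ of $B$ acts nondegenerately on $B$.

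We claim that $Y$ is a proper $G$-space. Let $e$ be the spectral projection of $D_1^2$ on $H$ for an interval $[0,L]$; it has finite rank. From $D_1^2\geq L(1-e)$ we get $r(1-\nu(e))\leq1/L$. Given a compact set $Y_0\subseteq Y$, we may therefore choose $L$ such that $\nu(e)\geq\frac34$ on $Y_0$. If $gY_0$ meets $Y_0$, then
\[
\tfrac32\leq\|\nu(e+g(e))\|\leq\|e+g(e)\|\leq1+\|e\,g(e)\| .
\]
As $H$ is a multiple of $\lambda$, this happens for only finitely many $g$. So $B$ is proper.

Finally, $R$ is strictly positive in $E$, because it has dense range on $\mathcal X$ and $r$ is strictly positive. Hence $\mathbf F=\mathbf DR^{1/2}$ is a multiplier of $E$, and $1-\mathbf F^2=R\in E$. With $\kappa=\sqrt{1+y^2}$ we have
\[
g(\mathbf F)-\mathbf F=\frac2\pi\int_0^\infty\operatorname{Re}\big((g(\mathbf D)+i\kappa)^{-1}-(\mathbf D+i\kappa)^{-1}\big)\,dy,
\]
and the integral converges in the norm of $E$. So the Hilbert module $E$, graded by left multiplication with the grading operator, together with $\mathbf F$ defines a class in $KK^G(\C,E)$. Evaluation at $t=0$ maps this class to $1_G$.
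\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-UCT}]
The implications (2)$\Rightarrow$(3)$\Rightarrow$(1) follow from \S\ref{sec-knuc} and Theorem~\ref{thm-main}. Assume (1).

We use the following results of Meyer and Nest \cite{MN}. Call a $G$-algebra \emph{weakly contractible} if it is $KK^K$-contractible for all finite subgroups $K$. A proper weakly contractible algebra is $KK^G$-contractible. There is a Dirac morphism $d\in KK^G(\mathsf P,\C)$ such that, for every $G$-algebra $A$, the cone of $d\otimes1_A$ is weakly contractible and $(d\otimes1_A)\rtimes_rG$ induces the assembly map. Moreover, $\mathsf P\rtimes_rG$ satisfies the UCT.

Let $N$ be weakly contractible, and let $h$ be either $K_*$ or $KK_*(C_r^*(G),\cdot)$. Both functors are half-exact, by \S\ref{sec-knuc}. Apply the exact functor $(N\otimes_{\max}\cdot)\rtimes G$ to the extension of Lemma~\ref{lem-proper}. The algebras $N\otimes_{\max}J$ and $N\otimes_{\max}B$ are $KK^G$-contractible, the second because it is proper and weakly contractible. So $h((N\otimes_{\max}E)\rtimes G)=0$. Since $1_G$ factors through $E$, we get $h(N\rtimes G)=0$. By $K$-amenability, $h(N\rtimes_rG)=0$ as well.

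For $h=K_*$ this is the Baum--Connes conjecture with coefficients. For the second choice of $h$, it shows that the unit of $KK(C_r^*(G),C_r^*(G))$ factors through $\mathsf P\rtimes_rG$. So $C_r^*(G)$ satisfies the UCT.
\end{proof}

We end by returning to the setting of \cite{BE}. The $K$-theory of all cross-sectional algebras over $G$ is now governed by a property of the single $C^*$-algebra $C_r^*(G)$.

\begin{corollary}
Let $G$ be a countable group. Suppose that $C_r^*(G)$ is $K$-nuclear, or that $G$ is measure equivalent to a $K$-amenable group. Let $\B$ be a separable Fell bundle over $G$, with dual coaction $\delta_\B$, and let $\rtimes_\mu$ be a correspondence crossed-product functor. Then the quotient maps $C^*(\B)\to C_\mu^*(\B)\to C_r^*(\B)$ are $KK$-equivalences, and
\[
K_*\big(C_\mu^*(\B)\big)\cong K_*^{\mathrm{top}}\big(G;\,C^*(\B)\rtimes_{\delta_\B}\widehat G\big).
\]
\end{corollary}

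\begin{proof}
The group is $K$-amenable by Theorem~\ref{thm-main} or Corollary~\ref{cor-ME}. For such groups the first assertion is proved in \cite[\S4.2]{BE}. By \cite[Theorem 3.1]{BE}, the algebra $C^*(\B)$ is stably isomorphic to $C^*(\B)\rtimes_{\delta_\B}\widehat G\rtimes G$. The second assertion therefore follows from Theorem~\ref{thm-UCT}.
\end{proof}

\end{document}
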